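\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ph}{\varphi}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sX}{\mathscr{X}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
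\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Non-perturbative renormalisation and Borel summability\\ of the $\Phi^4_4$ model at complex coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a non-Gaussian continuum limit of the $\Phi^4$ model on the four-dimensional torus, for small renormalised couplings off the positive real axis, negative couplings included. We prove that this limit is the Borel sum of the renormalised perturbation series, along every non-real direction of the open left half-plane. The Borel transform extends holomorphically to the whole half-plane lying to the left of the predicted first renormalon, cut along the negative axis from minus the instanton action. The proof uses a renormalisation group map for Gaussian measures with complex covariance. Its constants are controlled well enough to apply Levinson's $\log\log$ theorem in the Borel plane, so that no estimate on high-order Feynman diagrams is needed.
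\end{abstract}

\leftline{\small 2020 {\it Mathematical Subject Classification.\/} 81T08, 81T16, 81T17, 40G10.}

\tableofcontents

\section{Introduction}

The $\Phi^4_d$ model, a Gaussian free field in dimension $d$ perturbed by a quartic interaction, is the standard testing ground of renormalisation theory. For $d\le3$, its relation to perturbation theory is well understood. Finitely many counterterms remove the ultraviolet divergences. The renormalised series diverges, but Borel summation recovers the correlation functions from it~\cite{EMS,MS}.

One can move continuously towards $d=4$ by making the Green function more singular~\cite{BMS}. The resulting $\Phi^4_{4-\varepsilon}$ measures were obtained as subsequential limits in~\cite{DGR}. Berglund, Klose and Tapia~\cite{BKT} encoded their BPHZ counterterms, whose number grows like $1/\varepsilon$, in a Wick map, motivated by the question of what happens as the dimension approaches four. At that endpoint, two facts sit uneasily together. The renormalised series exists to all orders and describes an interacting field. Yet the continuum limits of the lattice measures are Gaussian for $d=4$~\cite{ADC}, as they are for $d>4$~\cite{Aiz,Fro}. It is then natural to ask whether the series is the expansion of anything at all.

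A conjectural answer dates from the 1970s. Symanzik~\cite{Sym} observed that the model should be asymptotically free at negative coupling. Lipatov~\cite{Lip} predicted that the Borel transform of the series has \emph{instanton} singularities on the negative axis. Lautrup, 't~Hooft and Parisi~\cite{Lau,tH,Par} predicted \emph{renormalon} singularities on the positive axis, the first one at $2/b$, where $b$ is the one-loop coefficient of the beta function. If there are no other obstructions, the series should be summable in complex directions.

Several parts of this picture have been established. De Calan and Rivasseau~\cite{dCR} proved that the Borel transform has a positive radius of convergence, and Kopper~\cite{Kop} gave a proof by flow equations. Building on~\cite{MNRS}, David, Feldman and Rivasseau~\cite{DFR} showed that the radius is at least $2/b$. These results concern a disc and do not produce a sum; see~\cite{Rag} for a recent discussion. On the constructive side, Gaw\k{e}dzki and Kupiainen~\cite{GKneg} obtained a continuum limit at negative coupling in the hierarchical approximation, and the planar part of the series was summed in~\cite{tHpl,Riv}. The full model has been controlled at positive coupling with a fixed ultraviolet cut-off~\cite{GKir,FMRS,BBS}, and it is then Borel summable in the bare coupling~\cite{FMRS}. To our knowledge, neither a non-Gaussian continuum limit of the full model nor the summability of its renormalised series has been established.

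In this work we prove both, on the four-dimensional torus. Theorem~\ref{thm:limit} constructs the continuum limit for small renormalised couplings $g$ in sectors exhausting $0<\pm\arg g<3\pi/2$. Theorem~\ref{thm:borel} continues the Borel transform to the half-plane $\Re t<2/b$, cut from the instanton point to $-\infty$, and identifies its Laplace transforms with the continuum limit.

The proof is a renormalisation group analysis in the tradition of~\cite{BY,BMS,Bry,BS}. From these works we take polymer activities, finite-range covariances and the use of zero-sum terms to cancel relevant parts. The covariance decomposition is the one of~\cite{Bau}. The idea of rotating the field in order to reach negative coupling is classical and is used in~\cite{GKneg}. We also use two ideas from the physics literature: a change of cut-off amounts to a quasi-local insertion~\cite{Pol}, and a rescaling of the field is a redundant perturbation~\cite{Weg}. What we add is a representation of complex Gaussian expectations that is compatible with polymer expansions, and an argument that turns cut-off estimates into analyticity in the Borel plane.

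Section~\ref{sec:result} defines the model and states the results. Section~\ref{sec:gauss} treats complex Gaussian expectations and the model with fixed cut-off. The renormalisation group map is constructed in Section~\ref{sec:map} and iterated in Section~\ref{sec:flow}. In Section~\ref{sec:proof} we remove the cut-off and prove the two theorems.

\section{Main result}\label{sec:result}

\subsection{The $\Phi^4_4$ model with an ultraviolet cut-off}

Let $\T=(\R/\mathbb Z)^4$, fix a mass $m>0$, and put $A=m^2-\Delta$. Let $\chi$ be a real even Schwartz function with Fourier transform supported in $[-1/8,1/8]$ and $\int_0^\infty\chi(s)^2s\dd s=1$. The covariance with cut-off $\Lambda$ is
\begin{equation}\label{eq:C}
 C_\Lambda=\int_{1/\Lambda}^\infty\chi(s\sqrt A)^2\,s\dd s\;.
\end{equation}
It has a smooth kernel and increases to $A^{-1}$ as $\Lambda\to\infty$. We write $\E_{C}$ for the centred Gaussian expectation with covariance $C$. For a bare coupling $\alpha>0$ and a mass counterterm $\beta$, set
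\[
 V(\phi)=\int_\T\bigl(\alpha\phi^4+\beta\phi^2\bigr)\dd x\;,\qquad
 \sZ(\psi)=\E_{C_\Lambda}\bigl[\e^{-V(\psi+\phi)}\bigr]\;.
\]
Given a field strength $Z$, the connected Schwinger functions $G_k$ are the derivatives at $f=0$ of
\begin{equation}\label{eq:W}
 W(f)=\log\frac{\E_{C_\Lambda}[\e^{\langle\phi,f\rangle/\sqrt Z-V(\phi)}]}{\E_{C_\Lambda}[\e^{-V(\phi)}]}
 =\frac{\langle f,C_\Lambda f\rangle}{2Z}+\log\frac{\sZ(C_\Lambda f/\sqrt Z)}{\sZ(0)}\;.
\end{equation}
We show in Section~\ref{ssec:fixed} that $\sZ$ continues analytically to $|\arg\alpha|<3\pi/2$ and $\beta\in\C$. This continuation defines the model at complex coupling. Throughout, $\alpha$ and the renormalised coupling $g$ live on the Riemann surface of the logarithm.

\subsection{Perturbative renormalisation}

Let $f_0=1$ and $f_1=\sqrt2\cos(2\pi x_1)$, and let $\hat C_0,\hat C_1$ be the corresponding eigenvalues of $C_\Lambda$. We only consider $\Lambda\ge\Lambda_0$, where $\Lambda_0\ge1$ is so large that $\hat C_1$ and $\hat C_0-\hat C_1$ are bounded below by a positive constant. We impose the \emph{renormalisation conditions}
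\begin{equation}\label{eq:cond}
 G_2(f_0,f_0)=\hat C_0\;,\qquad G_2(f_1,f_1)=\hat C_1\;,\qquad G_4(f_0,f_0,f_0,f_0)=-24\,g\,\hat C_0^4\;.
\end{equation}
They are the finite-volume form of the usual zero-momentum conditions on the mass, the field strength and the coupling. If we write $\log\sZ(tf_i)=\mathrm{const}-\Sigma_it^2-\Pi_it^4+O(t^6)$, they become
\begin{equation}\label{eq:cond2}
 Z=1-2\hat C_0\Sigma_0\;,\qquad \hat C_0\Sigma_0=\hat C_1\Sigma_1\;,\qquad \Pi_0=Z^2g\;.
\end{equation}

These equations determine $\alpha=g+O(g^2)$, $\beta$ and $Z$ as formal power series in $g$. Substituting them into a Schwinger function $F=G_k(\psi_1,\dots,\psi_k)$, with smooth test functions $\psi_i$, gives its \emph{renormalised perturbation series} $\sum_na_{n,\Lambda}g^n$.

For fixed $\Lambda$ and small $g$, the equations also have a unique actual solution with $\alpha/g$ near $1$ and $\beta$ near $0$ (Lemma~\ref{lem:fixed}). We continue this solution analytically along rays issuing from $g=0$. We denote the resulting bare coupling by $\alpha_\Lambda(g)$, the generating function by $W_\Lambda(f;g)$, and the Schwinger function by $F_\Lambda(g)$.

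\subsection{Main result}

The one-loop coefficient and the instanton action are
\[
 b=\frac{9}{2\pi^2}\;,\qquad
 S=\inf_{\phi\in H^1(\T,\R)\setminus\{0\}}\frac{\langle\phi,A\phi\rangle^2}{16\int\phi^4}\;.
\]
The Sobolev inequality gives $S>0$.

\begin{theorem}[Continuum limit]\label{thm:limit}
Let $\eta\in(0,1)$. For every sufficiently small $\delta>0$ there are $r,M>0$ such that the following holds on each of the two sectors
\[
 \mathscr S^\pm=\bigl\{0<|g|<r\;,\ \ \delta<\pm\arg g<\tfrac{3\pi}2-\delta\bigr\}\;.
\]
For all $\Lambda\ge\Lambda_0$, the function $W_\Lambda(f;g)$ is defined, holomorphic and bounded by $M$ for $g\in\mathscr S^\pm$ and $f$ in the unit ball of $H^8(\T,\C)$. It converges to a limit $W^\pm$, with
\[
 |W_\Lambda(f;g)-W^\pm(f;g)|\le M\Lambda^{-2+\eta}\;.
\]
The limit is invariant under the isometries of $\T$. It is not Gaussian, since $G_4(f_0,f_0,f_0,f_0)=-24g/m^8$. The bare coupling satisfies $\alpha_\Lambda(g)\log\Lambda\to-1/b$.
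\end{theorem}

Let $F^\pm(g)$ be the limit of $F_\Lambda(g)$ on $\mathscr S^\pm$.

\begin{theorem}[Borel summability]\label{thm:borel}
For every Schwinger function $F$, the limits $a_n=\lim_{\Lambda\to\infty}a_{n,\Lambda}$ exist. The Borel transform $B(t)=\sum_na_nt^n/n!$ converges near $0$ and extends holomorphically to
\[
 \Omega=\{t\in\C\colon\Re t<2/b\}\setminus(-\infty,-S]\;.
\]
If $\pi/2<\pm\theta<\pi$, then $B$ grows at most exponentially in a sector around the ray $\arg t=\theta$, and
\begin{equation}\label{eq:laplace}
 F^\pm(g)=\frac1g\int_0^{\e^{\ii\theta}\infty}\e^{-t/g}B(t)\dd t
\end{equation}
whenever $|\arg g-\theta|<\pi/2$ and $\Re(\e^{\ii\theta}/g)$ is large enough.
\end{theorem}

\begin{remark}
If the interaction is written $\lambda\phi^4/4!$, the point $2/b$ becomes $32\pi^2/3$, the predicted position of the first renormalon. Apart from the cut predicted by Lipatov, Theorem~\ref{thm:borel} therefore excludes all singularities to the left of this point. It contains a finite-volume version of the results of~\cite{dCR,DFR}, with radius $\min(2/b,S)$. We do not prove that $2/b$ and $-S$ are singular points, and we say nothing about $\Re t\ge2/b$.
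\end{remark}

\begin{remark}
There is no conflict with triviality. The bare coupling tends to $0$ along the negative axis, where the model is not given by a positive measure. We make no claim of reflection positivity. As in~\cite{BKT}, the volume is kept fixed.
\end{remark}

\subsection{Structure of the proof}

We write $\phi=h\ph$, with a complex $h$ of modulus roughly $|g|^{-1/4}$. In terms of $\ph$, the quartic interaction is stable, and the covariance is multiplied by the small complex number $\hbar=h^{-2}$. Section~\ref{sec:gauss} represents such a covariance by a product of complex measures of total variation close to one, carried by fields with a small imaginary part. This allows us to construct, in Section~\ref{sec:map}, a renormalisation group map of scale ratio $L$ that contracts the non-perturbative coordinate by almost $L^{-2}$.

In Section~\ref{sec:flow}, we solve the renormalisation conditions whenever $1/g$ stays away from the segment $[0,b\log\Lambda]$. In Section~\ref{sec:proof}, we show that doubling $\Lambda$ changes $F_\Lambda$ by roughly $\Lambda^{-2}$. It therefore changes the Borel transform by roughly $\Lambda^{-2+b\max(\Re t,0)}$, which explains the half-plane. Our constants grow only polynomially as $\arg g$ approaches $\pm3\pi/2$, and this lets us cross the segment $(-S,0]$.

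\section{Complex Gaussian expectations}\label{sec:gauss}

\subsection{Deformation of contours}

Consider a covariance $\Gamma=\sum_ae_a\otimes e_a$ on a flat torus. Here $a=(B,n)$, where $B$ ranges over a finite set and $n\ge1$, and the $e_a$ are real functions with $\|e_{B,n}\|_{H^8}=O(n^{-4})$. For $\Re\hbar>0$, define
\begin{equation}\label{eq:E}
 \E_{\hbar\Gamma}F=\lim_{k\to\infty}\int F\Bigl(\sum_{a\colon n\le k}\xi_ae_a\Bigr)\prod_{a\colon n\le k}\frac{\e^{-\xi_a^2/2\hbar}}{\sqrt{2\pi\hbar}}\dd\xi_a\;,
\end{equation}
where each $\xi_a$ is integrated over $\R$.

\begin{lemma}\label{lem:contour}
Let $\delta\in(0,1)$, $|\arg\hbar|\le\pi/2-\delta/4$, $\rho>0$ and $0\le\tau\le\delta/(64|\hbar|)$. Suppose that $F$ is holomorphic on an open subset of $H^8$ containing all sums $\sum\xi_ae_a$ with $|\Im\xi_a|\le\rho n$ and $\sum n^{-2}|\xi_a|^2<\infty$, and that
\[
 \Bigl|F\Bigl(\sum\xi_ae_a\Bigr)\Bigr|\le\exp\Bigl(\tau\sum n^{-2}|\xi_a|^2\Bigr)
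\]
for such $\xi$. Suppose that $F$ depends on the $\xi_{B,n}$ for at most $k_F$ values of $B$. Then the limit~\eqref{eq:E} exists. The limit and each of the approximating integrals are bounded by
\[
 \exp\bigl(Ck_F|\hbar|(\tau+\delta^{-1/2}\rho^{-2})\bigr)\;,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $o=\sqrt{\hbar/|\hbar|}$. By Cauchy's theorem, we may move $\xi_a$ to the contour made of the segment $[-\rho no,\rho no]$ and two horizontal half-lines. Let $m_a$ be the resulting complex measure. It has total mass $1$, and on the segment it is a positive Gaussian measure of variance $|\hbar|$. On a half-line, $\xi=\pm(\rho no+u)$ with $u\ge0$, and
\[
 \Re(\xi^2/\hbar)\ge|\hbar|^{-1}\bigl(\rho^2n^2+u^2\sin(\delta/4)\bigr)\;.
\]
Consequently,
\begin{align*}
 \int\e^{\tau n^{-2}|\xi|^2}\dd|m_a|
 &\le(1-2\tau|\hbar|n^{-2})^{-1/2}+C\delta^{-1/2}\e^{-\rho^2n^2/4|\hbar|}\\
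 &\le1+C|\hbar|(\tau+\delta^{-1/2}\rho^{-2})n^{-2}\;.
\end{align*}
Taking the product over $a$ gives the bound.

For the convergence, consider the product of the probability measures $|m_a|/\|m_a\|$. Almost surely, all but finitely many $\xi_a$ lie on their central segments, and $\sum n^{-2}|\xi_a|^2<\infty$. So $\sum\xi_ae_a$ converges in $H^8$, and the product of the densities of the $m_a$ converges boundedly. Dominated convergence completes the proof.
\end{proof}

By Vitali's theorem, $\E_{\hbar\Gamma}F$ is holomorphic in $\hbar$ and in any holomorphic parameter of $F$. For $\hbar>0$ it is the usual expectation. It therefore does not depend on the choice of the $e_a$, and it has all the symmetries of $\Gamma$. By Fubini's theorem, it factorises over functions of disjoint sets of variables $\xi_a$. Finally, with $\Delta_\Gamma=\sum_a\partial_{e_a}^2$, integration by parts gives the heat equation $\partial_\hbar\E_{\hbar\Gamma}F=\frac12\E_{\hbar\Gamma}\Delta_\Gamma F$ whenever the derivatives of $F$ satisfy bounds as in the lemma.

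\subsection{The model with a fixed cut-off}\label{ssec:fixed}

In this subsection, constants may depend on $\Lambda$ (locally uniformly) and on $\delta$. We use the Fourier modes as the $e_a$.

Consider entire functions on $H^8$ that grow at most polynomially on each strip $\|\Im\ph\|_{H^8}\le\mathrm{const}$. By Lemma~\ref{lem:contour}, convolution with $\E_{\hbar\Gamma}$ preserves this class for all $\Re\hbar>0$. The identity $\E_{\hbar\Gamma}\E_{\hbar\Gamma'}=\E_{\hbar(\Gamma+\Gamma')}$ holds on it, by analytic continuation from $\hbar>0$.

If $\Re(\alpha h^4)>0$, any polynomial times $\e^{-V(\psi+h\ph)}$ belongs to this class. We may thus set
\begin{equation}\label{eq:cont}
 \sZ(\psi)=\E_{h^{-2}C_\Lambda}\bigl[\e^{-V(\psi+h\ph)}\bigr]\;,\qquad |\arg h|<\frac\pi4\;,\quad|\arg(\alpha h^4)|<\frac\pi2\;.
\end{equation}
This is holomorphic in $(\alpha,\beta,h,\psi)$. For $\alpha,h>0$ it equals the original definition, so it is independent of $h$. It continues $\sZ$ to $|\arg\alpha|<3\pi/2$. The same applies with polynomial insertions.

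We use two classical results. The first is Watson's theorem (see~\cite{Sok}). Suppose that a function is holomorphic for small $\alpha$ with $|\arg\alpha|<\pi/2+\theta_0$, and has an expansion whose $n$th remainder is bounded by $C^{n+1}n!|\alpha|^n$. Then its Borel transform converges near $0$ and continues to $|\arg t|<\theta_0$. It grows at most exponentially in closed subsectors, and its Laplace transforms along the rays of this sector give back the function.

The second concerns a centred Gaussian vector $\phi$ in a separable Banach space. If $\sigma_0$ is the largest norm attained on its Cameron--Martin unit ball, then $\E\exp(\|\phi\|^2/2\sigma^2)<\infty$ for every $\sigma>\sigma_0$~\cite[Section~3.1]{LT}.

\begin{lemma}\label{lem:fixed}
Fix $\Lambda\ge\Lambda_0$ and $\delta>0$. There is $c>0$ such that for small $g$ with $|\arg g|<3\pi/2-\delta$, the conditions~\eqref{eq:cond} have exactly one solution with $|\alpha/g-1|<c$ and $|\beta|<c$. It is holomorphic in $g$, and $F_\Lambda(g)$ has the asymptotic expansion $\sum a_{n,\Lambda}g^n$. Moreover, for every $S'<S$,
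\begin{equation}\label{eq:jump}
 F_\Lambda(\e^{\ii\pi}x)-F_\Lambda(\e^{-\ii\pi}x)=O(\e^{-S'/x})\qquad\text{as }x\downarrow0\;.
\end{equation}
\end{lemma}

\begin{proof}
The quantities $G_k$, $\Sigma_i$ and $\Pi_i$ are rational expressions in moments $M(\alpha,\beta)=\E_{C_\Lambda}[P(\phi)\e^{-V(\phi)}]$, with $P$ a polynomial. Represent $M$ as in~\eqref{eq:cont} with $|h|=1$, and expand the integrand in $\alpha$. On a strip, its $n$th Taylor remainder is at most
\[
 C^{n+1}\frac{|\alpha|^n}{n!}(1+\|\ph\|_{H^8})^{4n+\deg P}\,\e^{C|\beta|\,\|\ph\|_{H^8}^2}\;.
\]
By Lemma~\ref{lem:contour}, the remainder of $M$ is at most $C^{n+1}n!|\alpha|^n$, uniformly for small $\beta$ and $|\arg\alpha|\le3\pi/2-\delta/2$.

To first order, $\Sigma_i=\beta+6C_\Lambda(0,0)\alpha+O(|\alpha|^2+|\beta|^2)$. Since the model is Gaussian at $\alpha=0$, we also have $\Pi_0=\alpha(1+O(|\alpha|+|\beta|))$. Eliminate $Z$ from~\eqref{eq:cond2} and divide the last equation by $g$. We obtain a holomorphic system for $(\alpha/g,\beta)$ on a fixed polydisc around $(1,0)$. As $g\to0$, it converges uniformly to a system that has $(1,0)$ as a non-degenerate solution. This gives existence, uniqueness and holomorphy, with $\alpha/g=1+O(g)$ and $\beta=O(g)$. Truncations of the formal solution solve the system to arbitrarily high order, which gives the asymptotic expansion.

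For~\eqref{eq:jump}, let $S'<S''<S$. Since $C_\Lambda\le A^{-1}$, the vector $\phi\in L^4(\T)$ has $16\sigma_0^4\le1/S$. Choose $\sigma>\sigma_0$ with $16\sigma^4<1/S''$. We have $\|\phi\|_{L^4}^{4n}\le(2\sigma^2)^{2n}(2n)!\exp(\|\phi\|_{L^4}^2/2\sigma^2)$ and $\|\phi\|_{L^2}\le\|\phi\|_{L^4}$. So for small $\beta$, the coefficient of $\alpha^n$ in $M$ is at most $C(16\sigma^4)^nn!$. The Borel transform of $M$ thus converges for $|t|\le S''$.

By Watson's theorem, the two determinations of $M$ near the negative axis are Laplace integrals along $\arg t=\pm(\pi-2\delta)$. Their difference is an integral over the parts $|t|\ge S''$ of these rays and the short arc of $|t|=S''$ joining them. If $1/\alpha=-1/x+O(1)$, it is $O(x^{-1}\e^{-S''\cos(2\delta)/x})$. Take $\delta$ so small that $S''\cos2\delta>S'$. The solution for $g=\e^{-\ii\pi}x$ then solves the system for $g=\e^{\ii\pi}x$ up to an error $O(\e^{-S'/x})$. Non-degeneracy gives~\eqref{eq:jump}.
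\end{proof}

\section{The renormalisation group map}\label{sec:map}

From now on we fix $\eta\in(0,1)$, take $\delta>0$ small depending on $\eta,m,\chi$, and set
\begin{equation}\label{eq:L}
 L=\lceil\delta^{-20/\eta}\rceil\;,\qquad\vartheta=\tfrac12L^{-2+\eta}\;.
\end{equation}

\noindent\textbf{Convention.} The constants $C,c>0$ depend only on $m$ and $\chi$. We write $x\lesssim y$ if $x\le L^py$. The exponent $p$ may change from line to line, but it never depends on $\delta$, $\Lambda$, $g$ or the scale. A \emph{small parameter} is a number $L^{-p}$ with such a $p$. When a new small parameter is introduced, it is chosen after all the earlier ones.

\subsection{Scales}

Define $N$ by $L^N\le\Lambda<L^{N+1}$. Put $s_{-1}=\infty$, $s_j=L^{-j}$ for $0\le j<N$, and $s_N=1/\Lambda$. Split the integral~\eqref{eq:C} over the intervals $[s_j,s_{j-1}]$, $0\le j\le N$.

At level $j$ we use the rescaled field $\phi_j(x)=L^{-j}\phi(L^{-j}x)$, which lives on the torus $\T_j$ of side $L^j$. Let $\Gamma_j$ be the $j$th piece of the covariance in these units. The torus $\T_j$ is tiled by closed unit cubes, called \emph{blocks}. For $j\ge1$ it is also tiled by \emph{big blocks} of side $L$, which we identify with the blocks of $\T_{j-1}$. For $j=0$, the torus itself counts as a big block. For a union of blocks $X$, set
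\[
 \|\ph\|_X^2=\int_X\bigl(|\ph|^2+|\nabla^8\ph|^2\bigr)\;.
\]
On a single block, this norm is equivalent to the $H^8$ norm and controls the $C^5$ norm.

For $j\ge1$, let $k_s$ be the kernel of $\chi(s\sqrt{L^{-2j}m^2-\Delta})$. Then
\[
 \Gamma_j(x-y)=\int_{L^js_j}^L\int_{\T_j}k_s(x-u)k_s(y-u)\dd u\,s\dd s\;.
\]
By finite propagation speed for the Klein--Gordon equation, $k_s$ is supported in $|x|\le s/8$, as in~\cite{Bau}. For each block $B$, expand $(s,u)\mapsto\sqrt s\,k_s(x-u)$ on $[L^js_j,L]\times B$ in orthonormal products of Legendre polynomials, ordered by degree. Call the coefficients $e_{B,n}(x)$. Each derivative of $k_s$ is $\lesssim1$, so
\[
 \Gamma_j=\sum_{B,n}e_{B,n}\otimes e_{B,n}\;,\qquad\|e_{B,n}\|_{H^8}\lesssim n^{-4}\;,
\]
and $e_{B,n}$ is supported within distance $L/8$ of $B$. For $j=0$ we use Fourier modes, which satisfy the same bound. We shall approximate $\E_{\hbar\Gamma_j}$ by
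\[
 \E^\flat F=\sum_{n=0}^4\frac{\hbar^n}{2^nn!}\,\Delta_{\Gamma_j}^nF(0)\;.
\]

\begin{lemma}\label{lem:fluct}
Given a small parameter $\sigma$, there is a small parameter $\sigma'$ with the following property. Let $U$ be a union of $k$ big blocks. Let $F$ be a function of $\zeta|_U$ that is holomorphic where $\|\Im\zeta\|_B<\delta/2$ for all $B\subset U$, and bounded there by $\exp(\sigma^{-2}\|\zeta\|_U^2)$. Then $|\Delta_{\Gamma_j}^nF(0)|\lesssim4^k$ for $n\le4$. If $|\hbar|<\sigma'$ and $|\arg\hbar|\le\pi/2-\delta/4$, then
\[
 |\E_{\hbar\Gamma_j}F|\le4^k\;,\qquad|\E_{\hbar\Gamma_j}F-\E^\flat F|\lesssim4^k|\hbar|^5\;.
\]
\end{lemma}

\begin{proof}
Only $k_F\lesssim k$ blocks $B$ have modes meeting $U$. Choose a small parameter $\rho$ such that $|\Im\xi_a|\le\rho n$ implies $\|\Im\zeta\|_B\le\delta/8$ for every $B$. We have $\|\zeta\|_U^2\lesssim\sum n^{-2}|\xi_a|^2$.

Cauchy's estimate, with shifts of $H^8$ norm at most $c\delta\sigma$, gives
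\[
 |\Delta_{\Gamma_j}^nF(\zeta)|\lesssim k^n\exp(2\sigma^{-2}\|\zeta\|_U^2)\qquad(n\le5)
\]
on this smaller strip. For small $\sigma'$, Lemma~\ref{lem:contour} bounds the expectation of any holomorphic function dominated by this exponential by $2^k$. The heat equation and Taylor's formula along $[0,\hbar]$ give the last estimate.
\end{proof}

\subsection{Polymers}

A \emph{polymer} $X$ is a union of blocks, and $|X|$ is their number. Blocks that touch count as connected. A connected polymer is \emph{small} if $|X|\le64$. The \emph{closure} $\bar X$ is the union of the big blocks containing a block of $X$, viewed as a polymer in $\T_{j-1}$. For connected $X$,
\begin{equation}\label{eq:closure}
 |\bar X|\le16(1+2|X|/L)\le16+|X|/4\;.
\end{equation}
To see this, traverse a spanning tree of $X$ and cut the walk into pieces of $L$ blocks. Each piece meets at most $16$ big blocks. We also use that at most $C^n$ connected polymers of size $n$ contain a given block.

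An \emph{activity} $K$ assigns to each connected polymer $X$ an even function $K(X,\ph)$ of $\ph|_X$. This function is holomorphic where $\|\Im\ph\|_B<\delta$ for all $B\subset X$. We require $K$ to be covariant under the isometries that preserve the tiling. Its norm is
\[
 \|K\|=\sup_{X,\ph}L^{|X|}\frac{|K(X,\ph)|}{w(X,\ph)}\;,\qquad
 w(X,\ph)=\exp\int_X\bigl(|\nabla^8\Re\ph|^2-(\Re\ph)^2\bigr)\;.
\]
For a general polymer, $K(X)$ denotes the product over its connected components. For $v\in\C^3$, define
\begin{gather*}
 V_v(X,\ph)=\int_X\bigl(v_1\ph^4+v_2\ph^2+v_3\nabla\ph\cdot\nabla\ph\bigr)\;,\\
 (v\circ K)(\ph)=\sum_X\e^{-V_v(\T_j\setminus X,\ph)}K(X,\ph)\;.
\end{gather*}

We need one stability bound. Suppose that $\Re v_1\ge1/8$, $|v_1|\le2/\delta$ and $|v_2|,|v_3|\le c$. If $\|\Im\ph\|_B<\delta$, then $|\Im\ph|\le C\delta$ on $B$, so that
\[
 \Re(v_1\ph^4)\ge\tfrac18(\Re\ph)^4-C|\Re\ph|^3-C\ge3(\Re\ph)^2-C\;.
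\]
For any polymer $U$ and any measurable $Y\subset U$, it follows that
\begin{equation}\label{eq:stab}
 |\e^{-V_v(Y,\ph)}|\le C^{|U|}\exp\Bigl(-3\int_Y(\Re\ph)^2+\tfrac1{10}\|\Re\ph\|_U^2\Bigr)\;.
\end{equation}

\subsection{Definition of the map}

Fix $j\ge1$, parameters $v$, $K$, $\hbar$, and a number $\omega\in[0.9,1.1]$. Write $V=V_v$. The fields at levels $j$ and $j-1$ are related by
\begin{equation}\label{eq:scale}
 \ph(x)=\omega L^{-1}\ph'(x/L)\;.
\end{equation}

\paragraph{Local parts.} Let $X$ be small, and let $B\subset X$ be a block with centre $x_B$. For a function $F$ of $\ph|_X$, holomorphic near $0$, put
\[
 T_BF(\ph)=\sum_{n=0}^5\frac1{n!}\,\partial_t^nF(\ph^t)\Big|_{t=0}\;,\qquad
 \ph^t(x)=\sum_{|a|\le4}t^{1+|a|}\,\partial^a\ph(x_B)\frac{(x-x_B)^a}{a!}\;.
\]
Thus $T_B$ retains the monomials in which the number of fields plus the number of derivatives is at most $5$. Set $P(X,B)=|X|^{-1}T_B(\e^{V(X)}K(X))$.

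By symmetry, the sum of $P(X,B)$ over small $X\supset B$ is a linear combination of $1$, $\ph^2$, $\ph^4$, $\nabla\ph\cdot\nabla\ph$ and $\Delta(\ph^2)$, evaluated at $x_B$. Hence there are unique numbers $R_0,\dots,R_3,y$, independent of $B$, such that
\begin{equation}\label{eq:R}
 \sum_{X\supset B}P(X,B)=T_B\Bigl[R(B)+y\int_B\Delta(\ph^2)\Bigr]\;,\qquad R(B)=R_0+V_{(R_1,R_2,R_3)}(B)\;.
\end{equation}
Define the additive functional $\tilde V$ by
\[
 \tilde V(B,\ph)=\E_{\hbar\Gamma_j}V(B,\ph+\zeta)-R(B,\ph)=\tilde v_0+V_{\tilde v}(B,\ph)\;.
\]
In terms of $\ph'$, its non-constant part is $V_{v'}$, where
\begin{equation}\label{eq:vprime}
 v'=\Bigl(\omega^4(v_1-R_1),\ \omega^2L^2\bigl(v_2+6\hbar\Gamma_j(0)v_1-R_2\bigr),\ \omega^2(v_3-R_3)\Bigr)\;.
\end{equation}

\paragraph{Zero-sum terms.} We introduce functions $J_\iota(Y,\ph)$, where the index $\iota$ is a block or a face. For a block $B$ and a small $Y\supset B$, let
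\[
 J_B(Y)=\mathbf 1_{Y=B}\sum_{X\supset B}P(X,B)-P(Y,B)\;.
\]
For a face $\iota$ and either of the two adjacent blocks $B$, let $J_\iota(B)=-y\int_\iota\partial_n(\ph^2)$, with $n$ the outward normal of $B$. In both cases $\sum_YJ_\iota(Y)=0$, and the sets $Y$ belonging to one $\iota$ touch each other.

\paragraph{The new activity.} In $(v\circ K)(\ph+\zeta)$, write
\[
 \e^{-V(B,\ph+\zeta)}=\e^{-\tilde V(B,\ph)}+I(B)\;,
\]
multiply by $1=\prod_\iota(1+\sum_YJ_\iota(Y,\ph))$, and expand. A term is specified by a polymer $X$, a polymer $X_1$ having no block in common with $X$, and a set of indices $\iota$ with a choice of $Y_\iota$ for each. Its \emph{pieces} are the components of $X$, the blocks of $X_1$ and the sets $Y_\iota$. For a connected polymer $U\subset\T_{j-1}$, let
\begin{equation}\label{eq:F}
 \sF(U,\ph',\zeta)=\e^{\tilde v_0L^4|U|}\sum\e^{-\tilde V(U\setminus(X\cup X_1),\ph)}\,K(X,\ph+\zeta)\prod_{B\subset X_1}I(B)\prod_\iota J_\iota(Y_\iota,\ph)\;,
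\end{equation}
where the sum is over the terms for which the union of the pieces has closure $U$. Finally, set
\[
 K'(U,\ph')=\E_{\hbar\Gamma_j}\sF(U,\ph',\cdot)\;,\qquad K^\flat(U,\ph')=\E^\flat\sF(U,\ph',\cdot)\;.
\]

\subsection{Estimates}

\begin{proposition}\label{prop:step}
There is a small parameter $\varrho$ with the following property. Let $|\kappa|=1/\delta$ and $\Re\kappa\ge1/3$, and suppose that $|v-(\kappa,0,0)|$, $\|K\|$ and $|\hbar|$ are less than $\varrho$. If $|\arg\hbar|\le\pi/2-\delta/4$, then $K'$ is an activity, $(v',K')$ is holomorphic in $(v,K)$, and
\begin{equation}\label{eq:exact}
 \E_{\hbar\Gamma_j}(v\circ K)(\ph+\zeta)=\e^{-\tilde v_0L^{4j}}\,(v'\circ K')(\ph')\;.
\end{equation}
The $R_i$ are linear in $K$, with $|R_i|+|\partial_vR_i|\lesssim\|K\|$, and
\begin{equation}\label{eq:Kbounds}
 \|K'\|\le\vartheta\|K\|+L^p|\hbar|\;,\qquad\|\partial_KK'\|\le\vartheta\;,\qquad\|\partial_vK'\|\lesssim\|K\|+|\hbar|\;.
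\end{equation}
Moreover, $\|K'-K^\flat\|\lesssim|\hbar|^5$. The activity $K^\flat$ is holomorphic in $(v,K,\hbar)$ and satisfies~\eqref{eq:Kbounds} without any restriction on $\arg\hbar$.
\end{proposition}

\begin{proof}
\emph{Step 1: bound on $\sF$.} Suppose that $|v-(\kappa,0,0)|$, $\|K\|$ and $|\hbar|$ are less than a small parameter $\sigma$, to be chosen. On the set $\max_B\|\ph\|_B<\delta$ and for small $X$, we have $|\e^{V(X)}K(X)|\le CL^{-|X|}\|K\|$. By Cauchy's estimate, the coefficients of $P(X,B)$, and hence $y$ and the $R_i$, are at most $C\delta^{-5}L^{-1}\|K\|$. This gives the bounds on the $R_i$. In particular, \eqref{eq:stab} applies to $v$, $\tilde v$ and $v'$.

Let $\ph'$ be in the domain of $K'(U)$, and let $\|\Im\zeta\|_B<\delta/2$ for $B\subset U$. By~\eqref{eq:scale} and the Sobolev inequality, $\|\Im\ph\|_B\le C\delta/L$. So $\ph+\zeta$ is in the domain of $K$. Write $\ph'_r=\Re\ph'$ and
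\[
 \tilde w(X)=\exp\int_{X/L}\Bigl(\tfrac1{10}|\nabla^8\ph'_r|^2-3(\ph'_r)^2\Bigr)\;.
\]
Under~\eqref{eq:scale}, $\int\ph^2$ is multiplied by $\omega^2L^2$ and $\int|\nabla^8\ph|^2$ by $\omega^2L^{-14}$. Therefore
\begin{equation}\label{eq:wt}
 w(X,\ph+t\zeta)\le\tilde w(X)\,\e^{2\|\zeta\|_X^2}\qquad(0\le t\le1)\;.
\end{equation}
This bounds the factor $K(X,\ph+\zeta)$.

To bound $I(B)$, interpolate linearly between $(\tilde V,\ph)$ and $(V,\ph+\zeta)$. The derivative of the exponent is $\lesssim(\sigma+\|\zeta\|_B)(1+\|\ph+t\zeta\|_B)^4$. By~\eqref{eq:stab} with $Y=U=B$, the exponential times $(1+\|\ph+t\zeta\|_B)^4$ is at most $Cw(B,\ph+t\zeta)$. Thus
\[
 |I(B)|\lesssim(\sigma+\|\zeta\|_B)\,\e^{2\|\zeta\|_B^2}\,\tilde w(B)\lesssim\sigma\,\e^{\sigma^{-2}\|\zeta\|_B^2}\,\tilde w(B)\;.
\]
Each factor $J_\iota$ is a polynomial of degree at most $4$ in the field on one block. If that block lies in the big block $B'$, then
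\[
 |J_\iota|\lesssim\sigma\exp\bigl(\|\ph'_r\|_{B'}^2/(90L^4)\bigr)\;,
\]
and at most $9L^4$ factors are attached to $B'$ in this way. The factor $\e^{-\tilde V}$ is bounded by~\eqref{eq:stab}, applied to $v'$ at level $j-1$.

Multiplying these bounds, we find that each term of~\eqref{eq:F} is at most
\begin{equation}\label{eq:term}
 C^{|U|}\,w(U,\ph')\,\e^{-\frac12\|\ph_r'\|_U^2}\,\e^{\sigma^{-2}\|\zeta\|_U^2}\prod_{\text{pieces }Y}\varsigma L^{-|Y|}\;,
\end{equation}
where $\varsigma\lesssim\sigma$ with an exponent independent of $\sigma$. Here $\|\zeta\|_U$ is taken at level $j$, and we used that $|Y|\le64$ for the pieces carrying $I$ or $J$.

By~\eqref{eq:closure}, $L^{2|U|}\le\prod_YL^{32+|Y|/2}$. A given set can occur as a piece in at most $C$ ways. So the sum over all terms of the last product in~\eqref{eq:term} is at most
\[
 L^{-2|U|}\exp\Bigl(C\varsigma L^{32}\sum_{Y\subset U\text{ connected}}L^{-|Y|/2}\Bigr)\le L^{-2|U|}\exp\bigl(C\varsigma L^{36}|U|\bigr)\;.
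\]
Choose $\sigma$ such that $C\varsigma L^{36}\le1$. Since $L$ is large,
\[
 |\sF(U,\ph',\zeta)|\le(4L)^{-|U|}\,w(U,\ph')\,\e^{\sigma^{-2}\|\zeta\|_U^2}\;.
\]
Lemma~\ref{lem:fluct} now shows that, for $|\hbar|<\sigma'$, the activities $K'$ and $K^\flat$ are well defined and holomorphic in the stated variables, with $\|K^\flat\|\lesssim1$ and $\|K'-K^\flat\|\lesssim|\hbar|^5$. They are even and covariant because the construction is.

\emph{Step 2: the identity.} Group the terms of the expansion according to the closure $U$ of the union of their pieces. All constraints on a term involve only pieces that touch. So the sum factorises over the components of $U$. Distinct components are at distance at least $L$, and no mode $e_a$ meets two of them. The expectation therefore factorises too, which gives~\eqref{eq:exact}.

\emph{Step 3: the linear part.} If $K=0$ and $\hbar=0$, then $K^\flat=0$. Let $\sL$ be the derivative $\partial_KK^\flat$ at this point, with $v=(\kappa,0,0)$. Only terms with a single piece contribute, and $I(B)=-\e^{-V(B)}R(B)$ to first order. Using~\eqref{eq:R} and the divergence theorem, we obtain
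\begin{align*}
 \sL K(U)={}&\sum_{\substack{\bar X=U\\X\text{ connected},\ |X|>64}}\e^{-V(U\setminus X)}K(X)
 +\e^{-V(U)}\sum_{\substack{\bar X=U\\X\text{ small}}}\frac1{|X|}\sum_{B\subset X}(1-T_B)\bigl(\e^{V(X)}K(X)\bigr)\\
 &-\e^{-V(U)}\sum_{\bar B=U}(1-T_B)\Bigl[R(B)+y\int_B\Delta(\ph^2)\Bigr]\;.
\end{align*}
In the first sum, $|U|\le|X|/2$ by~\eqref{eq:closure}. By~\eqref{eq:stab} and~\eqref{eq:wt}, its norm is at most $L^4\sum_{n>64}C^nL^{-n/2}\|K\|\le L^{-2}\|K\|$.

The other two sums have at most $CL^4$ terms, and $|U|\le\min(|X|,16)$. Each term has the form $\e^{-V(U)}(1-T_B)F$, where $F$ is bounded by $M_F=C\delta^{-5}L^{-|X|}\|K\|$ on the set $\max_{B_1\subset X}\|\ph\|_{B_1}<\delta$. Put $\Theta=1+\|\ph'\|_U$. We claim that
\begin{equation}\label{eq:contr}
 |\e^{-V(U)}(1-T_B)F|\le C\delta^{-6}L^{-6}M_F\,w(U,\ph')\;.
\end{equation}

Suppose first that $\Theta\le c\delta L$. For $|t|\le L$, we have $\|\ph^t\|_{B_1}\le C|t|\Theta/L$. So $t\mapsto F(\ph^t)$ is holomorphic and bounded by $M_F$ on a disc of radius at least $c'\delta L/\Theta\ge2$. Also, Taylor's formula along paths in $X$ gives $\|\ph-\ph^1\|_{B_1}\le CL^{-6}\Theta$. Cauchy's estimate then yields
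\[
 |(1-T_B)F|\le CM_F(\Theta/\delta L)^6\;.
\]
By~\eqref{eq:stab}, $|\e^{-V(U)}|\le Cw(U,\ph')\e^{-\|\ph'_r\|_U^2/2}$, and the last factor absorbs $\Theta^6$.

If instead $\Theta>c\delta L$, we bound the two parts of $(1-T_B)F$ separately. The polynomials that occur are at most $C\delta^{-5}L^{-|X|}\|K\|\,\Theta^5$. The term $\e^{-V(U\setminus X)}K(X)$ is bounded by~\eqref{eq:stab} and~\eqref{eq:wt}. In each case the factor $\e^{-\|\ph_r'\|_U^2/2}$ is still available, so we may insert $1\le(\Theta/c\delta L)^6$. This proves~\eqref{eq:contr}.

Summing over the terms and using~\eqref{eq:L}, we get $\|\sL\|\le C\delta^{-11}L^{-2}\le\vartheta/2$.

\emph{Step 4: conclusion.} The map $K^\flat$ is $\lesssim1$ on a polydisc whose radius is a small parameter, and it vanishes when $K=0$ and $\hbar=0$. On half this polydisc, Cauchy's estimate gives
\[
 \|\partial_vK^\flat\|\lesssim\|K\|+|\hbar|\;,\qquad\|\partial_KK^\flat-\sL\|\lesssim|v-(\kappa,0,0)|+\|K\|+|\hbar|\;,
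\]
and $\|K^\flat\|\lesssim|\hbar|$ at $K=0$. The same estimates hold for $K'$, because $K'-K^\flat$ is holomorphic in $(v,K)$ and $\lesssim|\hbar|^5$. Taking $\varrho$ small enough proves~\eqref{eq:Kbounds}.
\end{proof}

The last integration, at level $0$, is simpler. For $\|\ph\|_{\T_0}<\delta/4$ and under the assumptions of the proposition, Lemma~\ref{lem:fluct} gives
\begin{equation}\label{eq:last}
 \sG(\ph):=\log\E_{\hbar\Gamma_0}(v\circ K)(\ph+\zeta)=-V_v(\T_0,\ph)+\sG'(\ph)\;,\qquad|\sG'|\lesssim\|K\|+|\hbar|\;.
\end{equation}
After decreasing $\varrho$, Cauchy's estimate also gives $|\partial_v\sG'|\lesssim\|K\|+|\hbar|$ and $|\partial_K\sG'|\lesssim1$.

\section{The flow of the coupling constants}\label{sec:flow}

\subsection{The reference flow}

Let $r$ be a small parameter, to be chosen below. Define $\sD_\delta(\Lambda)$ as the set of $g$ with $0<|g|<r$ and $|\arg g|<3\pi/2-\delta$ such that
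\begin{equation}\label{eq:D}
 |\arg g|>\delta\qquad\text{or}\qquad b|g|\log\Lambda<1-\delta\;.
\end{equation}
This set decreases with $\Lambda$, always contains $\mathscr S^\pm$, and is stable under multiplication by numbers in $(0,1]$.

Fix $g\in\sD_\delta(\Lambda)$. For $0\le s\le b\log\Lambda$, we have $|1/g-s|\ge c\delta(1/|g|+s)$. The argument of $(1/g-s)^{-1}$ starts at $\arg g$ and stays within $\pi/2-\delta/2$ of a fixed angle $\theta_g$, with $|\theta_g|\le\pi-\delta/2$. Indeed, one can take
\[
 \theta_g=\begin{cases}0&\text{if }|\arg g|\le\delta\;,\\\pm(\pi+\delta)/2&\text{if }\delta<\pm\arg g\le\pi\;,\\\pm(\pi-\delta/2)&\text{if }\pm\arg g>\pi\;.\end{cases}
\]
With $\ell=b\log L$, define for $0\le j\le N$
\[
 \bar g_j=\frac1{1/g-j\ell}\;,\qquad h_j=\frac{\e^{-\ii\theta_g/4}}{(\delta|\bar g_j|)^{1/4}}\;,\qquad
 \gamma_j=\frac1{1/|g|+j}\;,\qquad\epsilon_j=L^{-j}+L^{j-N}\;.
\]
Then $\gamma_j\lesssim|\bar g_j|\lesssim\gamma_j$. The parameters $\kappa_j=\bar g_jh_j^4$, $\hbar_j=h_j^{-2}$ and $\omega_j=h_{j-1}/h_j$ satisfy the assumptions of Proposition~\ref{prop:step}, and $|\hbar_j|\lesssim\gamma_j^{1/2}$.

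At level $j$ we put $\phi_j=h_j\ph$. The running couplings $u_j=(g_j,\nu_j,z_j)$ are related to the parameter $v$ by $v^{(j)}=(h_j^4g_j,h_j^2\nu_j,h_j^2z_j)$. With $(R^g_j,R^\nu_j,R^z_j)=(h_j^{-4}R_1,h_j^{-2}R_2,h_j^{-2}R_3)$, equation~\eqref{eq:vprime} reads
\begin{equation}\label{eq:flow}
 g_{j-1}=g_j-R_j^g\;,\qquad\nu_{j-1}=L^2\bigl(\nu_j+6\Gamma_j(0)g_j-R_j^\nu\bigr)\;,\qquad z_{j-1}=z_j-R_j^z\;.
\end{equation}
The construction of Section~\ref{sec:map} commutes with multiplying the field by a positive number. So in terms of $\phi_j$, the map does not depend on the moduli $|h_j|$, which only fix the norms.

The bare model corresponds to $u_N=(\alpha,L^{-2N}\beta,0)$ and $K_N=0$. If the trajectory starting there stays in the domain of Proposition~\ref{prop:step}, then \eqref{eq:cont} and~\eqref{eq:exact} give
\begin{equation}\label{eq:ZG}
 \log\sZ(\psi)=\mathrm{const}+\sG(\psi/h_0)\;.
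\end{equation}

We look for such a trajectory by parametrising its increments. Let $c_0=0$ and $c_j=\Gamma_j(0)+L^{-2}c_{j-1}$, so that $c_j\lesssim1$. Let $\mathsf m=4\pi^2\hat C_1/(\hat C_0-\hat C_1)$. Let $\sX$ be the polydisc of all $x=(x_0,x_0',(x_j,x_j',x_j'')_{1\le j\le N})$ with
\begin{gather*}
 |x_0|<\gamma_0^{5/4}\;,\qquad|x_0'|<\gamma_0^{9/10}\;,\\
 |x_j|<\gamma_j^{1/4}+\epsilon_j\gamma_j^{-1/4}\;,\qquad|x_j'|<\gamma_j^{3/2}\;,\qquad|x_j''|<\gamma_j^{19/10}+\epsilon_j\gamma_j^{3/2}\;.
\end{gather*}
To $x\in\sX$ we associate couplings $u_j$, with $\nu_j=\mu_j-6c_jg_j$, by
\begin{equation}\label{eq:ux}
\begin{aligned}
 g_0&=g+x_0\;,& 1/g_j&=1/g_{j-1}-\ell-x_j\;,\\
 z_N&=0\;,& z_{j-1}&=z_j-x_j''\;,\\
 \mu_0&=\mathsf mz_0+x_0'\;,\qquad&\mu_{j-1}&=L^2\mu_j-x_j'\;.
\end{aligned}
\end{equation}
Summing these recursions gives
\begin{equation}\label{eq:sizes}
\begin{gathered}
 |g_j/\bar g_j-1|\lesssim\gamma_j^{1/4}\;,\qquad|z_j|\lesssim\gamma_j^{9/10}\;,\qquad|\mu_j|\lesssim\gamma_j^{3/2}+L^{-j}\gamma_j^{9/10}\;,\\
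 |g_j-g_{j-1}|\lesssim\gamma_j^{7/4}\;,\qquad|z_j-z_{j-1}|\lesssim\gamma_j^{3/2}\;.
\end{gathered}
\end{equation}
Hence $|v^{(j)}_1-\kappa_j|\lesssim\gamma_j^{1/4}$ and $|v^{(j)}_2|+|v_3^{(j)}|\lesssim\gamma_j^{2/5}$.

Using these $v^{(j)}$ as inputs, define $K_N=0$ and $K_{j-1}=K'(v^{(j)},K_j)$. By~\eqref{eq:Kbounds}, $\|K_j\|\lesssim\gamma_j^{1/2}$. The $K_j$, and the numbers $R_j^g,R_j^\nu,R_j^z$ computed from $(v^{(j)},K_j)$, are holomorphic functions of $x\in\sX$.

\subsection{Second-order terms}

\begin{lemma}\label{lem:second}
For $x\in\sX$ and $1\le j\le N$,
\[
 |R_j^g-\ell g_j^2|\lesssim\gamma_j^{23/10}+\epsilon_j\gamma_j^{9/5}\;,\qquad
 |R_j^\nu|\lesssim\gamma_j^{17/10}\;,\qquad
 |R_j^z|\lesssim\gamma_j^2+\epsilon_j\gamma_j^{17/10}\;.
\]
\end{lemma}

\begin{proof}
For $j=N$, all three quantities $R_N$ vanish and $\epsilon_N\ge1$, so there is nothing to prove. Let $j<N$, and put $\gamma=\gamma_j$, $n=\lceil10|\log\gamma|\rceil$ and $N'=\min(N,j+n)$. By~\eqref{eq:Kbounds}, replacing $K_{N'}$ by $0$ changes $K_j$ by at most $\gamma^{10}$. Using $K^\flat$ instead of $K'$ at the levels $j<i\le N'$ changes $K_j$ by $\lesssim\gamma^{5/2}$. Both changes affect $R_j^g,R_j^\nu,R_j^z$ by $\lesssim\gamma^3$, so we make them. Note that $\gamma_i$ is comparable to $\gamma$ on this range.

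\emph{Step 1: reduction to second order.} Replace each $u_i$ by $\lambda u_i$, and run the maps in the algebra of formal series in $\lambda$ whose coefficients are polynomials in $\phi_i$. In this algebra the expectation acts by Wick's rule. The only first-order terms in~\eqref{eq:F} are single factors $I(B)$. Their expectation vanishes to first order, by the choice of $\tilde V$. So all $K_i$ are $O(\lambda^2)$, and for $\bullet\in\{g,\nu,z\}$ we have, formally,
\[
 R_j^\bullet=\lambda^2Q_j^\bullet(u)+O(\lambda^3)\;.
\]

Now put $\lambda=\tau^2$ and replace $h_i$ by $\tau^{-1/2}h_i$. At each level, this replaces $(v_1,v_2,v_3,\hbar)$ by $(v_1,\tau v_2,\tau v_3,\tau\hbar)$. A monomial $\lambda^k\phi^l$, which always has $l\le4k$, becomes a multiple of $\tau^{2k-l/2}\ph^l$. The formal series thus become power series in $(\tau,\ph)$. Modulo $\tau^5$, they are the Taylor series of the functions generated by $K^\flat$, since $\E^\flat$ agrees with Wick's rule modulo $\tau^5$. Therefore
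\begin{gather*}
 R_1(\tau)=\tau^2h_j^4Q_j^g+O(\tau^4)\;,\\
 R_2(\tau)=\tau^3h_j^2Q_j^\nu+O(\tau^5)\;,\qquad R_3(\tau)=\tau^3h_j^2Q_j^z+O(\tau^5)\;.
\end{gather*}
By Proposition~\ref{prop:step}, these three functions are holomorphic and $\lesssim1$ for $|\tau|\le T=L^{-p}\gamma^{-2/5}$. Cauchy's estimate, with evaluation at $\tau=1$, gives
\begin{equation}\label{eq:Qbounds}
\begin{aligned}
 |Q_j^g|&\lesssim\gamma^{9/5}\;,&|R_j^g-Q_j^g|&\lesssim\gamma^{13/5}\;,\\
 |Q_j^{\nu}|+|Q_j^z|&\lesssim\gamma^{17/10}\;,\qquad&|R_j^{\nu}-Q_j^{\nu}|+|R_j^z-Q_j^z|&\lesssim\gamma^{5/2}\;.
\end{aligned}
\end{equation}
This proves the bound on $R_j^\nu$.

\emph{Step 2: freezing the couplings.} For $j\le i\le N'$, let $u_i^\circ=(g_j,-6c_ig_j,z_j)$. This sequence solves~\eqref{eq:flow} with the terms $R$ omitted. By~\eqref{eq:sizes}, for $|\tau|\le T$ the parameters $v$ attached to $u$ and to $u^\circ$ differ by $\lesssim n\gamma^{3/5}+\epsilon_j\lesssim\gamma^{1/2}+\epsilon_j$. By~\eqref{eq:Kbounds}, so do the two versions of $R_1(\tau)$ and of $R_3(\tau)$. Hence
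\begin{equation}\label{eq:freeze}
\begin{aligned}
 |Q_j^g(u)-Q_j^g(u^\circ)|&\lesssim\gamma^{9/5}(\gamma^{1/2}+\epsilon_j)\;,\\
 |Q_j^z(u)-Q_j^z(u^\circ)|&\lesssim\gamma^{17/10}(\gamma^{1/2}+\epsilon_j)\;.
\end{aligned}
\end{equation}

\emph{Step 3: computation for $u^\circ$.} Consider the exact formal trajectory starting from $\lambda u^\circ_{N'}$. Its couplings are $\lambda u_i^\circ+\lambda^2u_i^{(2)}+\dots$, and its activities are $\lambda^2K_i^{(2)}+\dots$. The $K_i^{(2)}$ only involve first-order couplings, so they are the ones that define $Q_i(u^\circ)$.

Let $V_i$ and $V_i^{(2)}$ be the potentials with couplings $u_i^\circ$ and $u_i^{(2)}$. Let $\Gamma_{>i}$ be the covariance integrated out above level $i$, in the units of that level, so that $\Gamma_{>N'}=0$. Take the logarithm of~\eqref{eq:exact} to second order and use the chaos expansion of the variance. Up to a constant,
\begin{equation}\label{eq:var}
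 -V_i^{(2)}+\sum_XK_i^{(2)}(X)=\frac12\sum_{k\ge1}\frac1{k!}\bigl\langle D^kV_i,\Gamma_{>i}^{\otimes k}D^kV_i\bigr\rangle\;.
\end{equation}

At second order, a term of~\eqref{eq:F} consists of two factors $I$ or of a single piece. By induction, $K_i^{(2)}(X)=0$ unless $|X|\le2$. For $i\ge1$, these activities are unchanged if all tori are enlarged by a common factor while the kernels are kept fixed. We may therefore test~\eqref{eq:var} on constant fields, and on $\cos(p\cdot x)$ with $p\to0$.

By~\eqref{eq:R}, the coefficient of $\phi^4$ per unit volume on the left is $Q_i^g-g_i^{(2)}$. The coefficient of $|p|^2$ in the symbol of the quadratic part is $Q_i^z-z_i^{(2)}$. The corresponding coefficients on the right are
\begin{align*}
 M_i^g&=36g_j^2\int\Gamma_{>i}^2-48g_j^2c_i\int\Gamma_{>i}\;,\\
 M_i^z&=-24g_jz_jc_i\int\Gamma_{>i}-9g_j^2c_i^2\int|x|^2\Gamma_{>i}-6g_j^2\int|x|^2\Gamma_{>i}^3\;.
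\end{align*}
By~\eqref{eq:flow}, $g_{i-1}^{(2)}=g_i^{(2)}-Q_i^g=-M_i^g$, and similarly for $z$. So
\[
 Q_j^g(u^\circ)=M_j^g-M_{j+1}^g\;,\qquad Q_j^z(u^\circ)=M_j^z-M_{j+1}^z\;.
\]

It remains to evaluate these differences. Put $\epsilon'=L^{-j}+L^{j-N'}\le\epsilon_j+\gamma^{10}$. We have
\[
 c_i=L^{2i}\int_{s_i}^1L^{-4i}\!\int\chi\bigl(\sqrt{p^2+m^2s^2}\bigr)^2\frac{\dd^4p}{(2\pi)^4}\,\frac{\dd s}{s^3}\;,\qquad
 \int\Gamma_{>i}=L^{2i}\int_{s_{N'}}^{s_i}\chi(sm)^2s\dd s\;.
\]
Since $\chi$ is even, the integrands are smooth in $m^2s^2$. For $i=j,j+1$, each of the two quantities thus equals a constant independent of $i$, up to an error $\lesssim\epsilon'$. Hence $|c_j\int\Gamma_{>j}-c_{j+1}\int\Gamma_{>j+1}|\lesssim\epsilon'$.

The integrals $\int\Gamma^2$ and $\int|x|^2\Gamma^3$ are scale invariant, so we may compare levels $j$ and $j+1$ in the units of level $j$. There $|\Gamma_{>j}(x)|+|\Gamma_{>j+1}(x)|\le C|x|^{-2}$, both kernels are supported in $|x|\le1$, and their difference is $\lesssim1$. It follows that $|Q_j^z(u^\circ)|\lesssim|g_j|^2+\epsilon'|g_jz_j|$. Finally,
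\[
 \int\Gamma_{>j}^2-\int\Gamma_{>j+1}^2
 =2\int_{s_{j+1}}^{s_j}\frac{\dd s}s\int_{s_{N'}/s}^1u\dd u\int\frac{\dd^4p}{(2\pi)^4}\,
 \chi\bigl(\sqrt{p^2+m^2s^2}\bigr)^2\chi\bigl(u\sqrt{p^2+m^2s^2}\bigr)^2\;.
\]
Up to an error $\lesssim\epsilon'$, we may set $m=0$, extend the $u$-integral to $0$ and replace $\int\dd s/s$ by $\log L$. With $\Phi(s)=\int_0^s\chi(u)^2u\dd u$, the result is
\[
 \frac{\log L}{4\pi^2}\int_0^\infty\Phi'\Phi\dd s=\frac{\log L}{8\pi^2}\;.
\]
As $36/(8\pi^2)=b$, we get $|Q_j^g(u^\circ)-\ell g_j^2|\lesssim\epsilon'|g_j|^2$. Together with~\eqref{eq:Qbounds} and~\eqref{eq:freeze}, this proves the lemma.
\end{proof}

\subsection{Solving the renormalisation conditions}

\begin{proposition}\label{prop:solve}
There is a small parameter $r$ such that, for every $\Lambda\ge\Lambda_0$, the solution of Lemma~\ref{lem:fixed} continues along rays to $\sD_\delta(\Lambda)$. At each point of this domain, it is the initial condition of a trajectory of the form~\eqref{eq:ux} with $x\in\sX$. Moreover, $|W_\Lambda(f;g)|\lesssim1$ for $\|f\|_{H^8}\le1$.
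\end{proposition}

\begin{proof}
For $x\in\sX$, define $\Sigma_i$ and $\Pi_0$ through the right-hand side of~\eqref{eq:ZG}, and put $Z=1-2\hat C_0\Sigma_0$. By~\eqref{eq:last},
\begin{equation}\label{eq:IR}
 |\Sigma_0-\mu_0|+|\Sigma_1-\mu_0-4\pi^2z_0|\lesssim\gamma_0\;,\qquad|\Pi_0-g_0|\lesssim\gamma_0^{3/2}\;,\qquad|Z-1|\lesssim\gamma_0^{9/10}\;.
\end{equation}
Define a holomorphic map $x\mapsto\hat x$ by
\begin{gather*}
 \hat x_0=x_0+Z^2g-\Pi_0\;,\qquad\hat x_0'=x_0'-\frac{\hat C_0\Sigma_0-\hat C_1\Sigma_1}{\hat C_0-\hat C_1}\;,\\
 \hat x_j=\frac1{g_j-R_j^g}-\frac1{g_j}-\ell\;,\qquad\hat x_j'=L^2R_j^\nu+6c_{j-1}R_j^g\;,\qquad\hat x_j''=R_j^z\;.
\end{gather*}
A fixed point is exactly a solution of~\eqref{eq:flow} and~\eqref{eq:cond2}. By~\eqref{eq:IR} and Lemma~\ref{lem:second},
\begin{gather*}
 |\hat x_0|\lesssim\gamma_0^{3/2}\;,\qquad|\hat x_0'|\lesssim\gamma_0\;,\\
 |\hat x_j|\lesssim\gamma_j^{3/10}+\epsilon_j\gamma_j^{-1/5}\;,\qquad|\hat x_j'|\lesssim\gamma_j^{17/10}\;,\qquad|\hat x_j''|\lesssim\gamma_j^2+\epsilon_j\gamma_j^{17/10}\;.
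\end{gather*}
So $\sX$ is mapped into $L^p|g|^{1/20}\sX$, which lies in $\frac1{10}\sX$ if $r$ is small. By Cauchy's estimate, the map is a contraction on $\frac12\sX$, in the norm whose unit ball is $\sX$. It has a unique fixed point, which lies in $\frac1{10}\sX$.

Keep the norms fixed and vary $g$ slightly in the definition of $\hat x_0$. The fixed point then depends holomorphically on $g$. Along a ray, $\theta_g$ is constant, the equations do not depend on the $|h_j|$, and the sets of admissible sequences vary continuously. By uniqueness, these local solutions continue one another.

As $g\to0$ at fixed $\Lambda$, \eqref{eq:sizes} gives $\alpha/g=g_N/g\to1$ and $\beta=L^{2N}\nu_N\to0$. So we have continued the solution of Lemma~\ref{lem:fixed}. The bound on $W_\Lambda$ follows from~\eqref{eq:W}, \eqref{eq:ZG} and~\eqref{eq:last}, since $\delta|h_0|$ is large.
\end{proof}

\section{Removal of the cut-off}\label{sec:proof}

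\subsection{Dependence on the cut-off}

\begin{proposition}\label{prop:rate}
Let $\Lambda_0\le\Lambda\le\Lambda'$, $g\in\sD_\delta(\Lambda')$ and $\|f\|_{H^8}\le1$. Then
\[
 |W_{\Lambda'}(f;g)-W_\Lambda(f;g)|\lesssim\Lambda^{-2+\eta}\;.
\]
\end{proposition}

\begin{proof}
For $\Lambda\le L^p$ the claim follows from Proposition~\ref{prop:solve}, so we assume that $\Lambda$ is larger. At the solution given by that proposition, consider a variation $(\dot s,\dot\alpha,\dot\beta,\dot Z)$ of $(\log\Lambda,\alpha,\beta,Z)$ that satisfies the linearisation of~\eqref{eq:cond} at fixed $g$. Put $\lambda=-\dot Z/Z$ and $\mathsf n=|\dot s|+|\lambda|$. We will show that $|\lambda|\le|\dot s|$ and $|\dot W(f)|\lesssim\Lambda^{-2+\eta}|\dot s|$.

\emph{Step 1: the variation is an activity.} Write $C$ for $C_\Lambda$ in this step. Changing $Z$ rescales the field. This is equivalent to varying the covariance by $\lambda C$ and the potential by $-\frac\lambda2\langle\phi,V'(\phi)\rangle$. In turn, varying the covariance by $\lambda CAC$ is equivalent to varying the potential by $-\frac\lambda2\langle\phi,A\phi\rangle$. The total variation is thus equivalent to varying the covariance and the potential by
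\begin{align*}
 D&=\dot s\,\Lambda\partial_\Lambda C+\lambda(C-CAC)\;,\\
 \dot V&=\int(\dot\alpha\phi^4+\dot\beta\phi^2)-\tfrac\lambda2\bigl(\langle\phi,V'(\phi)\rangle+\langle\phi,A\phi\rangle\bigr)\;.
\end{align*}
Differentiating~\eqref{eq:W}, with $\tilde f=f/\sqrt Z$, gives
\begin{equation}\label{eq:Wdot}
 \dot W(f)=\tfrac12\langle\tilde f,D\tilde f\rangle+\langle\nabla\log\sZ(C\tilde f),D\tilde f\rangle+\mathscr H(C\tilde f)-\mathscr H(0)\;,
\end{equation}
where
\[
 \mathscr H(\psi)=\sZ(\psi)^{-1}\,\E_C\Bigl[\bigl(\tfrac12\Delta_D\e^{-V}-\dot V\e^{-V}\bigr)(\psi+\phi)\Bigr]\;.
\]
These identities hold for $\alpha>0$. They only involve polynomial insertions, so they extend by analytic continuation, as does differentiability in $\Lambda$.

With $\Phi$ as in the proof of Lemma~\ref{lem:second}, we have $D=\Lambda^{-2}d(\sqrt A/\Lambda)$, where
\[
 d(s)=\dot s\,\chi(s)^2+\lambda\,\Phi(s)(1-\Phi(s))/s^2\;.
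\]
This is an even Schwartz function, entire of exponential type at most $1/2$. Therefore $D$ has norm at most $C\Lambda^{-2}\mathsf n$ on $H^8$. In the units of level $N$, its kernel is $\lesssim\mathsf n$ and has range at most $1/2$.

Now $\Delta_D\e^{-V}=(\langle V',DV'\rangle-\Delta_DV)\e^{-V}$. Split the integrals over single blocks and pairs of touching blocks. This exhibits $\frac12\Delta_D\e^{-V}-\dot V\e^{-V}$ as the derivative of $v\circ K$ at $(v^{(N)},0)$ in a direction $(\dot v^{(N)},\dot K_N)$. In terms of $\ph$, the kernel is multiplied by $\hbar_N$. Using~\eqref{eq:stab}, we get
\begin{equation}\label{eq:UV}
 \|\dot K_N\|\lesssim|\hbar_N|\,\mathsf n\;,\qquad\dot v_3^{(N)}=-\tfrac12\lambda h_N^2\;.
\end{equation}
Propagate this direction by the derivative of the renormalisation group map, obtaining $(\dot v^{(j)},\dot K_j)$. By~\eqref{eq:exact}, $\mathscr H(\psi)$ equals the variation $\dot\sG(\psi/h_0)$ of~\eqref{eq:last}, up to a constant.

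\emph{Step 2: the conditions at level $0$.} Insert $f=tf_i$ in~\eqref{eq:Wdot}. The $f_i$ are eigenfunctions of $D$. The variations of the right-hand sides of~\eqref{eq:cond} are $O(\Lambda^{-2}\mathsf n)$ for the first two conditions and $O(|g|\Lambda^{-2}\mathsf n)$ for the third. So the $t^2$ coefficients of $\mathscr H(tf_i)$ are $\lesssim\Lambda^{-2}\mathsf n$, and the $t^4$ coefficient of $\mathscr H(tf_0)$ is $\lesssim|g|\Lambda^{-2}\mathsf n$.

The corresponding three coefficients of $\dot\sG$ are therefore $\lesssim\mathsf e:=|h_0|^2\Lambda^{-2}\mathsf n$. The same three coefficients of $V_v$ determine $v$. By~\eqref{eq:last} and the derivative bounds following it,
\begin{equation}\label{eq:v0}
 |\dot v^{(0)}|\le M\bigl(\|\dot K_0\|+\mathsf e\bigr)
\end{equation}
for some $M=L^p$.

\emph{Step 3: the linearised flow.} Enlarging $M$ if necessary, \eqref{eq:vprime} and Proposition~\ref{prop:step} give
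\[
 |\dot v^{(j)}|\le3|\dot v^{(j-1)}|+M\|\dot K_j\|\;,\qquad\|\dot K_{j-1}\|\le\vartheta\|\dot K_j\|+\varepsilon|\dot v^{(j)}|\;,
\]
with $\varepsilon\lesssim|g|^{1/2}$. We decrease $r$ so that $2M\varepsilon\le\vartheta$. We claim that
\begin{equation}\label{eq:cone}
 |\dot v^{(j)}|\le2M\|\dot K_j\|+4^jM\mathsf e\;.
\end{equation}
For $j=0$ this follows from~\eqref{eq:v0}. If it holds for $j-1$, then
\[
 |\dot v^{(j)}|\le(1+6\vartheta)M\|\dot K_j\|+6M\varepsilon|\dot v^{(j)}|+3\cdot4^{j-1}M\mathsf e\;.
\]
Since $6\vartheta\le1/2$ and $6M\varepsilon\le1/4$, it holds for $j$. Consequently $\|\dot K_{j-1}\|\le2\vartheta\|\dot K_j\|+\frac12\vartheta4^j\mathsf e$. Iterating,
\begin{equation}\label{eq:K0}
 \|\dot K_0\|\le(2\vartheta)^N\|\dot K_N\|+\mathsf e\;.
\end{equation}

\emph{Step 4: conclusion.} Combine~\eqref{eq:UV} with~\eqref{eq:cone} at $j=N$, and use $|h_0|\lesssim|h_N|$ and $4^N\le\Lambda$. This gives $|\lambda|\lesssim(\gamma_N+\Lambda^{-1})\,\mathsf n$. For small $r$ and $\Lambda\ge L^p$, it follows that $|\lambda|\le\mathsf n/2$, that is, $|\lambda|\le|\dot s|$.

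If $\dot s=0$, then $\mathsf n=0$, so $\dot v^{(N)}=0$ and the whole variation vanishes. The Jacobian of~\eqref{eq:cond} with respect to $(\alpha,\beta,Z)$ is thus invertible. This holds along the entire ray from $0$ to $g$. By the implicit function theorem, and the uniqueness near $0$ in Lemma~\ref{lem:fixed}, the continued solution is continuously differentiable in $\Lambda$.

Now take $\dot s=1$. Since $(2\vartheta)^N\lesssim\Lambda^{-2+\eta}$, the bounds~\eqref{eq:v0} and~\eqref{eq:K0} give $|\dot\sG|\lesssim|h_0|^2\Lambda^{-2+\eta}$ on the ball $\|\ph\|_{\T_0}<\delta/4$. The function $\dot\sG$ is even. So the Schwarz lemma yields $|\mathscr H(C_\Lambda\tilde f)-\mathscr H(0)|\lesssim\Lambda^{-2+\eta}$. The other terms of~\eqref{eq:Wdot} are $\lesssim\Lambda^{-2}$. Integrating in $\log\Lambda$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}

The sectors $\mathscr S^\pm$ lie in $\sD_\delta(\Lambda)$ for every $\Lambda$. Existence, holomorphy, boundedness and the rate of convergence therefore follow from Propositions~\ref{prop:solve} and~\ref{prop:rate}. Invariance under isometries holds for $\alpha>0$, and it is preserved by analytic continuation and by limits. The value of $G_4$ is the limit of~\eqref{eq:cond}. Finally, $\alpha_\Lambda=g_N$, and $g_N/\bar g_N\to1$ by~\eqref{eq:sizes}, while $\bar g_N\log\Lambda\to-1/b$. \qed

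\subsection{Proof of Theorem~\ref{thm:borel}}

In this subsection, constants may also depend on the Schwinger function $F$. By Cauchy's estimate in $f$, Propositions~\ref{prop:solve} and~\ref{prop:rate} apply to $F_\Lambda$.

\paragraph{The Borel transform with cut-off.} For $|\arg t|\le\pi-2\delta$, define
\begin{equation}\label{eq:BL}
 B_\Lambda(t)=\frac1{2\pi\ii}\int\e^{tq}F_\Lambda(1/q)\frac{\dd q}q\;,\qquad
 q=\e^{-\ii\arg t}\Bigl(H-\frac\delta2|y|+\ii y\Bigr)\;,\quad y\in\R\;,
\end{equation}
where
\[
 H=\frac2r+\bigl((\cos\arg t)_++4\delta\bigr)\,b\log\Lambda\;.
\]
On this contour, $1/q\in\sD_\delta(\Lambda)$. Indeed, $|q|>1/r$ and $|\arg q|<3\pi/2-\delta$. Moreover, a point with $|\arg q|\le\delta$ and $|q|\le b\log\Lambda/(1-\delta)$ satisfies
\[
 \Re(\e^{\ii\arg t}q)\le\bigl((\cos\arg t)_++3\delta\bigr)b\log\Lambda\;,\qquad|\Im(\e^{\ii\arg t}q)|\le2b\log\Lambda\;,
\]
so it cannot lie on the contour.

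By Cauchy's theorem, the integral does not change if $H$ is increased, and it does not depend on $\delta$. It defines a holomorphic function on $\C\setminus(-\infty,0]$.

For $t>0$, deform the contour into a large arc $|q|=q_0$, $|\arg q|\le\pi$, followed by the two sides of the negative axis. The arc contributes an entire function of $t$. By~\eqref{eq:jump}, the rest is holomorphic for $\Re t>-S$. So $B_\Lambda$ is holomorphic on $\C\setminus(-\infty,-S]$.

Fubini's theorem and the residue at $q=1/g$ give $F_\Lambda(g)=g^{-1}\int_0^\infty\e^{-t/g}B_\Lambda(t)\dd t$ for small $g>0$. Comparing asymptotic expansions, we find
\begin{equation}\label{eq:taylor}
 B_\Lambda^{(n)}(0)=a_{n,\Lambda}\;.
\end{equation}

\paragraph{Convergence away from the negative axis.} Let $\Lambda\le\Lambda'\le2\Lambda$. Use the contour belonging to $\Lambda'$ for both cut-offs. Proposition~\ref{prop:rate} and $1/r\lesssim1$ give
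\begin{equation}\label{eq:Bdiff}
 |B_{\Lambda'}(t)-B_\Lambda(t)|\le\frac{CL^p}{|t|}\,\e^{L^p|t|}\,\Lambda^{-2+\eta+b(\Re t)_++4b\delta|t|}\;.
\end{equation}
Take a compact subset of $\{\Re t<2/b\}\setminus(-\infty,0]$. We can choose $\eta$, and then $\delta$, so small that the exponent of $\Lambda$ is uniformly negative on it. Summing over dyadic cut-offs shows that $B_\Lambda$ converges uniformly there.

\paragraph{Convergence across the negative axis.} We use Levinson's theorem~\cite[Chapter~VII]{Koo}, which states the following. Let $\mathsf M\colon(0,1)\to[\e,\infty)$ be non-increasing with $\int_0^1\log\log\mathsf M(y)\dd y<\infty$. Then the holomorphic functions on a rectangle $(x_-,x_+)\times(-1,1)$ that satisfy $|f(x+\ii y)|\le\mathsf M(|y|)$ for $y\ne0$ are uniformly bounded on each compact subset.

Take the rectangle $(-S,1)\times(-1,1)$ and $\eta=1/4$. For $t=x+\ii y$ in the rectangle with $y\neq0$, apply~\eqref{eq:Bdiff} with $\delta=c|y|$. Here $c$ is so small that $\delta$ is admissible, $|\arg t|\le\pi-2\delta$ and $4b\delta|t|\le1/4$. Since $b<1/2$, the exponent of $\Lambda$ is at most $-1$. By~\eqref{eq:L}, $L$ is bounded by a fixed power of $1/|y|$, and $p$ does not depend on $\delta$. Hence, for some $p'$,
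\[
 \Lambda\,|B_{\Lambda'}(t)-B_\Lambda(t)|\le\exp\bigl(C|y|^{-p'}\bigr)\;.
\]
Levinson's theorem shows that $B_{\Lambda'}-B_\Lambda=O(1/\Lambda)$, locally uniformly in the rectangle.

Thus $B_\Lambda$ converges locally uniformly on all of $\Omega$ to a holomorphic function $B$. By~\eqref{eq:taylor}, the limits $a_n$ exist and $B^{(n)}(0)=a_n$.

\paragraph{Summation.} Let $\pi/2<\theta<\pi$; the other sign is symmetric. Choose $\delta$ such that $\pi/2+3\delta\le\theta\le\pi-3\delta$, and let $|\arg t-\theta|\le\delta$. The contour in~\eqref{eq:BL} then satisfies $1/q\in\mathscr S^+$ for every $H\ge2/r$. We may thus take $H=2/r$ for all $\Lambda$. By Theorem~\ref{thm:limit} and dominated convergence,
\[
 B(t)=\frac1{2\pi\ii}\int\e^{tq}F^+(1/q)\frac{\dd q}q\;.
\]
In particular, $|B(t)|\le C_\delta\,\e^{2|t|/r}$ in this sector for $|t|\ge1$. Let $|\arg g-\theta|<\pi/2$ and $\Re(\e^{\ii\theta}/g)>2/r$. Fubini's theorem gives
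\[
 \frac1g\int_0^{\e^{\ii\theta}\infty}\e^{-t/g}B(t)\dd t=\frac1{2\pi\ii}\int\frac{F^+(1/q)}{q\,(1-gq)}\dd q=F^+(g)\;,
\]
where the last step closes the contour around $q=1/g$. This is~\eqref{eq:laplace}. \qed

\begin{thebibliography}{99}\small

\bibitem{Aiz} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. I, II. \emph{Comm. Math. Phys.} 86 (1982), 1--48.

\bibitem{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021), 163--235.

\bibitem{Bau} R.~Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields} 157 (2013), 817--845.

\bibitem{BBS} R.~Bauerschmidt, D.~C. Brydges and G.~Slade. Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model. \emph{J. Stat. Phys.} 157 (2014), 692--742.

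\bibitem{BKT} N.~Berglund, T.~Klose and N.~Tapia. Perturbative renormalisation of the $\Phi^4_{4-\varepsilon}$ model via generalized Wick maps. arXiv:2507.03820.

\bibitem{Bry} D.~C. Brydges. Lectures on the renormalisation group. In \emph{Statistical Mechanics}, IAS/Park City Math. Ser. 16, Amer. Math. Soc., 2009, 7--93.

\bibitem{BMS} D.~C. Brydges, P.~K. Mitter and B.~Scoppola. Critical $(\Phi^4)_{3,\epsilon}$. \emph{Comm. Math. Phys.} 240 (2003), 281--327.

\bibitem{BS} D.~C. Brydges and G.~Slade. A renormalisation group method. V. A single renormalisation group step. \emph{J. Stat. Phys.} 159 (2015), 589--667.

\bibitem{BY} D.~C. Brydges and H.-T. Yau. Grad $\phi$ perturbations of massless Gaussian fields. \emph{Comm. Math. Phys.} 129 (1990), 351--392.

\bibitem{dCR} C.~de Calan and V.~Rivasseau. Local existence of the Borel transform in Euclidean $\Phi^4_4$. \emph{Comm. Math. Phys.} 82 (1981), 69--100.

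\bibitem{DFR} F.~David, J.~Feldman and V.~Rivasseau. On the large order behavior of $\Phi^4_4$. \emph{Comm. Math. Phys.} 116 (1988), 215--233.

\bibitem{DGR} P.~Duch, M.~Gubinelli and P.~Rinaldi. Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime. arXiv:2303.18112.

\bibitem{EMS} J.-P. Eckmann, J.~Magnen and R.~S\'en\'eor. Decay properties and Borel summability for the Schwinger functions in $P(\Phi)_2$ theories. \emph{Comm. Math. Phys.} 39 (1975), 251--271.

\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau and R.~S\'en\'eor. Construction and Borel summability of infrared $\Phi^4_4$ by a phase space expansion. \emph{Comm. Math. Phys.} 109 (1987), 437--480.

\bibitem{Fro} J.~Fr\"ohlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions. \emph{Nuclear Phys. B} 200 (1982), 281--296.

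\bibitem{GKir} K.~Gaw\k{e}dzki and A.~Kupiainen. Massless lattice $\varphi^4_4$ theory: rigorous control of a renormalizable asymptotically free model. \emph{Comm. Math. Phys.} 99 (1985), 197--252.

\bibitem{GKneg} K.~Gaw\k{e}dzki and A.~Kupiainen. Non-trivial continuum limit of a $\phi^4_4$ model with negative coupling constant. \emph{Nuclear Phys. B} 257 (1985), 474--504.

\bibitem{tH} G.~'t~Hooft. Can we make sense out of ``quantum chromodynamics''? In \emph{The Whys of Subnuclear Physics} (Erice, 1977), Plenum, 1979, 943--982.

\bibitem{tHpl} G.~'t~Hooft. Rigorous construction of planar diagram field theories in four dimensional Euclidean space. \emph{Comm. Math. Phys.} 88 (1983), 1--25.

\bibitem{Koo} P.~Koosis. \emph{The Logarithmic Integral I}. Cambridge University Press, 1988.

\bibitem{Kop} C.~Kopper. On the local Borel transform of perturbation theory. \emph{Comm. Math. Phys.} 295 (2010), 669--699.

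\bibitem{Lau} B.~Lautrup. On high order estimates in QED. \emph{Phys. Lett. B} 69 (1977), 109--111.

\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem{Lip} L.~N. Lipatov. Divergence of the perturbation theory series and the quasiclassical theory. \emph{Sov. Phys. JETP} 45 (1977), 216--223.

\bibitem{MNRS} J.~Magnen, F.~Nicol\`o, V.~Rivasseau and R.~S\'en\'eor. A Lipatov bound for $\Phi^4_4$ Euclidean field theory. \emph{Comm. Math. Phys.} 108 (1987), 257--289.

\bibitem{MS} J.~Magnen and R.~S\'en\'eor. Phase space cell expansion and Borel summability for the Euclidean $\varphi^4_3$ theory. \emph{Comm. Math. Phys.} 56 (1977), 237--276.

\bibitem{Par} G.~Parisi. Singularities of the Borel transform in renormalizable theories. \emph{Phys. Lett. B} 76 (1978), 65--66.

\bibitem{Pol} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nuclear Phys. B} 231 (1984), 269--295.

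\bibitem{Rag} A.~Ragin. Could four-dimensional $\phi^4$ theory exist beyond the usual triviality arguments? arXiv:2610.12672.

\bibitem{Riv} V.~Rivasseau. Construction and Borel summability of planar 4-dimensional Euclidean field theory. \emph{Comm. Math. Phys.} 95 (1984), 445--486.

\bibitem{Sok} A.~D. Sokal. An improvement of Watson's theorem on Borel summability. \emph{J. Math. Phys.} 21 (1980), 261--263.

\bibitem{Sym} K.~Symanzik. A field theory with computable large-momenta behaviour. \emph{Lett. Nuovo Cimento} 6 (1973), 77--80.

\bibitem{Weg} F.~J. Wegner. Some invariance properties of the renormalization group. \emph{J. Phys. C} 7 (1974), 2098--2108.

\end{thebibliography}

\end{document}
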